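# A short proof that expanding, highly connected graphs are Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a graph on at least $66k$ vertices is Hamiltonian if every set of fewer than $k$ vertices expands by a factor of $2$ and any two disjoint sets of $k$ vertices are joined by an edge. The proof is elementary and self-contained, and takes about two pages. The result contains the Hamiltonicity criterion of Hefetz, Krivelevich and Szabó in its full range. It also contains, with an explicit constant, the theorem of Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov that expanders are Hamiltonian.

## 1. Introduction

For a vertex set $S$ in a graph $G=(V,E)$, let $N(S)$ be the set of vertices outside $S$ that have a neighbour in $S$. Hefetz, Krivelevich and Szabó proved the following criterion.

**Theorem A** ([6, Theorem 1.1]). *Let $n$ be sufficiently large, let $12\le d\le e^{\sqrt[3]{\log n}}$, and put*
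$$m=\frac{\log n\cdot\log\log\log n}{\log\log n\cdot\log d}.$$
*An $n$-vertex graph is Hamiltonian if it satisfies:*

- **P1.** *$|N(S)|\ge d|S|$ whenever $|S|\le n/(dm)$.*
- **P2.** *There is an edge between any two disjoint sets of at least $n/(4130m)$ vertices each.*

### Previous proofs

The natural approach is to apply Pósa rotations [10] at both ends of a longest path, and then use P2 to close a cycle. The obstacle is that rotations at one end interfere with rotations at the other.

The proof in [6] handles this in three stages. It grows endpoint sets level by level, in order to bound the number of rotations. It proves, by a nested iterative procedure, that most vertices are good initial pivots. Finally, it cuts the path into short segments, averages over ordered and oriented sequences of unbroken segments, and rotates in two auxiliary graphs. The averaging is the source of the iterated logarithms.

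The strongest previous result of this kind is due to Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov. Call a graph on $n\ge3$ vertices a *$K$-expander* if $|N(S)|\ge K|S|$ whenever $|S|<n/(2K)$, and there is an edge between any two disjoint sets of at least $n/(2K)$ vertices each.

**Theorem B** ([3]). *For every sufficiently large $K$, every $K$-expander is Hamiltonian.*

Theorem B settled a conjecture of Krivelevich and Sudakov [8] on pseudorandom graphs, following progress by Glock, Munhá Correia and Sudakov [5]. Its proof is considerably longer than that of Theorem A. It uses rotations of linear forests, a procedure for balancing path lengths, and a linking structure built from sorting networks. As stated, it does not cover small expansion factors such as $d=12$.

Recent theorems of Bradač and Janzer [2] and Müyesser [9] need only weak expansion. They concern regular graphs of at least polylogarithmic degree, so they do not cover Theorem A. I know of no earlier proof of Theorem A simpler than the original.

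### What is new

We give a shorter proof of a statement that is stronger than both theorems.

**Theorem 1.** *Let $k$ be a positive integer, and let $G$ be a graph on $n\ge66k$ vertices such that*

- **(i)** *$|N(S)|\ge2|S|$ whenever $|S|<k$;*
- **(ii)** *there is an edge between any two disjoint sets of at least $k$ vertices each.*

*Then $G$ is Hamiltonian.*

The proof does not count rotations. It uses no averaging, randomness, auxiliary graphs or gadgets, and it assumes no outside result. There are two main ideas.

1. The expansion of all small sets is witnessed inside a single set $Z$ of fewer than $7k$ vertices. Rotations with pivots in $Z$ therefore produce many endpoints, while any subpath that avoids $Z$ stays intact. We keep such a subpath as a *reserve*. By spending $14k$ of its vertices, we can turn a non-Hamilton cycle into a longer cycle.
2. The reserve can be *refilled*. As long as it has $16k$ vertices, we can move another vertex of the cycle into it without changing the vertex set of the cycle. So the reserve never runs out.

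Section 2 proves four short lemmas, and Section 3 proves Theorem 1. Section 4 deduces Theorem A, and Theorem B for all $K\ge66$.

**Credit.** Lemma 2 is Pósa's lemma [10] with restricted pivots. Rotating the two ends inside disjoint parts of a path is an idea used in [3, 5, 6], and rotations that avoid a reserved subpath appear in [5]. Lemma 3 plays the role of the good-pivot lemma of [6]. Its proof is a variant of the standard removal of a maximal non-expanding set (see [3]). The tight-set technique in Lemma 4 is familiar from proofs of Hall's theorem and from Friedman and Pippenger [4]. Lemma 5 is the depth-first search argument of Ben-Eliezer, Krivelevich and Sudakov [1]; see also [7]. To my knowledge, this use of a small witness set, the refilling step and Theorem 1 are new.

## 2. Four lemmas

Throughout Sections 2 and 3, $G=(V,E)$ satisfies the hypotheses of Theorem 1. Write $N[S]=S\cup N(S)$. If $|S|\ge k$, then by (ii) fewer than $k$ vertices lie outside $N[S]$. Thus
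$$|N[S]\cap W|>|W|-k\qquad\text{for all } S,W\subseteq V \text{ with } |S|\ge k. \tag{1}$$

For a path or cycle $P$, let $|P|$ be its number of vertices. A path has a first and a last vertex, but "$P$ contains $L$" means that $L$ is a subpath of $P$ in either direction.

For a path $P$, let $N_P[S]$ consist of $S$ and all vertices joined to $S$ by an edge of $P$. Then $|N_P[S]|\le3|S|$, and the inequality is strict if $S$ contains an end of $P$.

Suppose $P=v_1\dots v_t$ is a path and $v_iv_t\in E$. The *rotation with pivot $v_i$* replaces $P$ by
$$v_1\dots v_i\,v_t\,v_{t-1}\dots v_{i+1}.$$
It preserves the vertex set and the first vertex. The only edge it can delete is $v_iv_{i+1}$, which joins the pivot to the new last vertex.

For $W\subseteq V$, let $S(P,W)$ be the set of last vertices of the paths obtained from $P$ by zero or more rotations with pivots in $W$.

**Lemma 2.** *If $S=S(P,W)$, then $N[S]\cap W\cap V(P)\subseteq N_P[S]$.*

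*Proof.* Suppose that $w$ belongs to the left side but not to $N_P[S]$. Every deleted edge has an end in $S$, so no edge of $P$ at $w$ is ever deleted. Since $w$ is never the last vertex and the first vertex is fixed, $w$ has the same neighbours on every rotated path as on $P$.

Now $w$ is adjacent in $G$ to some $s\in S$. Take a rotated path ending at $s$ and rotate it with pivot $w$. This shows that a neighbour of $w$ on $P$ lies in $S$, a contradiction. ∎

Call a path $P$ *flexible* if the paths with the same vertex set and first vertex as $P$ have at least $k$ different last vertices. Given two disjoint flexible paths, (ii) gives an edge between their sets of possible last vertices. This yields the following operation.

> **Joining.** If $P_1,P_2$ are vertex-disjoint flexible paths with first vertices $x_1,x_2$, then there is a path from $x_1$ to $x_2$ with vertex set $V(P_1)\cup V(P_2)$.

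A *block* is a path with exactly $7k$ vertices. The point of the next lemma is that the exceptional set depends only on the block, and not on the path around it.

**Lemma 3.** *For every block $L$ there is a set $B(L)\subseteq V$ with $|B(L)|<k$ such that every path that contains $L$ and has its last vertex outside $B(L)$ is flexible.*

*Proof.* Let $I$ be the set of the $7k-2$ interior vertices of $L$. Call $S\subseteq V$ *closed* if $N[S]\cap I\subseteq N_L[S]$. A union of closed sets is closed. No closed set has $k\le|S|<2k$, since (1) would then give
$$6k-2<|N[S]\cap I|\le3|S|\le6k-3.$$
Hence the union of two closed sets of size less than $k$ again has size less than $k$. Let $B(L)$ be the union of all closed sets of size less than $k$. By induction, $|B(L)|<k$.

Let $P$ contain $L$. A vertex of $I$ has the same neighbours on $P$ as on $L$, so $S(P,I)$ is closed by Lemma 2. This set contains the last vertex of $P$. If that vertex is outside $B(L)$, it follows that $|S(P,I)|\ge k$. ∎

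**Lemma 4.** *There is a set $Z\subseteq V$ with $|Z|<7k$ such that*
$$|N[S]\cap Z|\ge3|S|\qquad\text{for all } S\subseteq V\text{ with }|S|<2k. \tag{2}$$

*Proof.* By (i) and (1), the set $Z=V$ satisfies (2). Take an inclusion-minimal $Z$ satisfying (2), and suppose that $|Z|\ge7k$.

Put $f(S)=|N[S]\cap Z|$, and call $S$ *tight* if $|S|<2k$ and $f(S)=3|S|$. By (1), $f(S)>6k$ whenever $|S|\ge k$, so every tight set has size less than $k$. If $S$ and $T$ are tight, then $|S\cup T|<2k$. Since $N[S\cap T]\subseteq N[S]\cap N[T]$, we also have
$$f(S\cup T)\le f(S)+f(T)-f(S\cap T)\le3|S|+3|T|-3|S\cap T|=3|S\cup T|.$$
By (2), $S\cup T$ is therefore tight.

Thus the union $T^*$ of all tight sets is tight, and $f(T^*)<3k<|Z|$. Delete from $Z$ a vertex outside $N[T^*]$. This leaves $f$ unchanged on tight sets and lowers it by at most one on other sets. So (2) still holds, contradicting minimality. ∎

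Fix such a set $Z$.

**Lemma 5.** *The graph $G-Z$ contains a cycle with at least $n-11k$ vertices.*

*Proof.* We maintain a partition of $V\setminus Z$ into two sets $A,U$ and a path $P$, with no edge between $A$ and $U$. Start with $U=V\setminus Z$. While $|U|>|A|$, do the following. If $P$ is empty, move a vertex from $U$ to $P$. Otherwise, extend $P$ at its last vertex by a vertex of $U$ if possible, and move that last vertex to $A$ if not.

Each step lowers $|U|-|A|$ by one, so we stop with $|U|=|A|$. By (ii), both sets then have size less than $k$, so $|P|\ge n-9k$. By (ii) again, there is an edge between the first $k$ and the last $k$ vertices of $P$. It closes the required cycle. ∎

## 3. Proof of Theorem 1

Call a pair $(C,R)$ *admissible* if $C$ is a cycle and $R$, the *reserve*, is a subpath of $C$ with
$$V(R)\cap Z=\emptyset\qquad\text{and}\qquad16k\le|R|\le30k.$$
By Lemma 5, there is an admissible pair with $|C|\ge n-11k\ge55k$. Choose an admissible pair with $|C|$ maximum and, subject to that, with $|R|$ maximum. The rest of the cycle is a path $Q=C-V(R)$, with $|Q|\ge25k$.

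Orient $C$, and write $v^-$ and $v^+$ for the predecessor and successor of $v$. In this orientation, let $R$ run from $r$ to $r'$, and let $Q$ run from $q$ to $q'$. Let $L_1$ and $L_2$ be the blocks formed by the first and the last $7k$ vertices of $R$. Let $L_3$ and $L_4$ be the blocks formed by the first and the last $7k$ vertices of $Q$. These four blocks are disjoint. Write $B_i=B(L_i)$.

### Step 1. Refilling the reserve: $|R|=30k$

Suppose that $|R|<30k$. Define
$$
\begin{aligned}
U&=\{u\in V(R)\setminus V(L_1\cup L_2):\ u^+\notin B_2\},\\
W&=\{w\in V(Q)\setminus V(L_3\cup L_4):\ w\notin Z\cup B_1,\ \ w^-\notin B_3,\ \ w^+\notin B_4\}.
\end{aligned}
$$
Then
$$|U|\ge16k-14k-k=k,\qquad |W|\ge25k-14k-7k-3k=k.$$
By (ii), there is an edge $uw$ with $u\in U$ and $w\in W$. The following four paths partition $V(C)$.

| Path | Route | Contains | Last vertex |
|---|---|---|---|
| $P_1$ | from $r$ forwards along $R$ to $u$, then to $w$ | $L_1$ | $w\notin B_1$ |
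| $P_2$ | from $r'$ backwards along $R$ to $u^+$ | $L_2$ | $u^+\notin B_2$ |
| $P_3$ | from $q$ forwards along $Q$ to $w^-$ | $L_3$ | $w^-\notin B_3$ |
| $P_4$ | from $q'$ backwards along $Q$ to $w^+$ | $L_4$ | $w^+\notin B_4$ |

By Lemma 3, all four are flexible. Joining $P_1$ and $P_2$ gives a path $R'$ from $r$ to $r'$ with vertex set $V(R)\cup\{w\}$. Joining $P_3$ and $P_4$ gives a path $Q'$ from $q$ to $q'$ with vertex set $V(Q)\setminus\{w\}$.

Together with the edges $r'q$ and $q'r$, these two paths form a cycle $C'$ on $V(C)$. Since $w\notin Z$ and $|R'|=|R|+1\le30k$, the pair $(C',R')$ is admissible. This contradicts the maximality of $|R|$.

Hence $|R|=30k$. So $R$ consists of $L_1$, then a path $R_0$ with $16k$ vertices, and then $L_2$.

### Step 2. Spending the reserve: $C$ is a Hamilton cycle

Suppose that $X=V\setminus V(C)$ is nonempty. Then there is an edge $xy$ with $x\in X$ and $y\in V(Q)$. If $|X|\ge k$, this follows from (ii). If $|X|<k$, then (2) gives $|N[X]\cap Z|>|X|$. So $N(X)$ contains a vertex of $Z$, and this vertex lies on $C$ but not on $R$.

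The path that starts with $xy$ and then goes around $C$ has $|C|+1$ vertices and contains $R$. Let $P$ be a longest path containing $R$, so that $|P|>|C|$.

A rotation with pivot in $Z$ deletes no edge of $R$, because $R$ avoids $Z$. Hence every path obtained from $P$ by such rotations is again a longest path containing $R$. In particular, its last vertex has no neighbour outside $V(P)$. So $S=S(P,Z)$ satisfies $N[S]\subseteq V(P)$. Since $S$ contains an end of $P$, Lemma 2 gives
$$|N[S]\cap Z|\le|N_P[S]|<3|S|.$$
By (2), this forces $|S|\ge2k>|B_1\cup B_2|$.

We can therefore replace $P$ by a longest path containing $R$ that has the same first vertex and whose last vertex is outside $B_1\cup B_2$. Reverse this path and apply the same argument once more. We may now assume that both ends of $P$ lie outside $B_1\cup B_2$.

Deleting $V(R_0)$ from $P$ leaves two disjoint paths, one containing $L_1$ and the other containing $L_2$. Direct both away from $R_0$. Their last vertices are the ends of $P$, so both are flexible by Lemma 3. Joining them gives a path on $V(P)\setminus V(R_0)$ whose ends are the two vertices next to $R_0$ on $P$.

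Putting $R_0$ back gives a cycle $C'$ on $V(P)$ that contains $R_0$. The pair $(C',R_0)$ is admissible and $|C'|>|C|$, contradicting the maximality of $|C|$.

Hence $X$ is empty, and $C$ is a Hamilton cycle. ∎

## 4. Theorems A and B

**Proof of Theorem A.** Put $k=\lceil n/(4130m)\rceil$. For large $n$, uniformly over the stated range of $d$, we have $m\ge1$ and $dm\le n$, and hence also $n\ge66k$. Property P2 gives (ii).

To check (i), let $|S|<k$, so that $|S|<n/(4130m)$. If $|S|\le n/(dm)$, then P1 gives $|N(S)|\ge2|S|$. Otherwise choose $S'\subseteq S$ of size $\lfloor n/(dm)\rfloor\ge n/(2dm)$. By P1,
$$|N[S]|\ge|N(S')|\ge\frac{n}{2m}\ge3|S|,$$
so again $|N(S)|\ge2|S|$. Theorem 1 now applies. ∎

The same deduction, with $m=\log n/\log d$ and with $1035$ in place of $4130$, gives the variant for $12\le d\le\sqrt n$ stated in [6, Section 2.4].

**Proof of Theorem B, for every $K\ge66$.** Put $k=\lceil n/(2K)\rceil$. Conditions (i) and (ii) follow from the definition of a $K$-expander. If $k=1$, the graph is complete, and it is Hamiltonian because $n\ge3$. If $k\ge2$, then $n>2K(k-1)\ge66k$, and Theorem 1 applies. ∎
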